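\documentclass[11pt]{article}
\usepackage{fullpage,times,paralist,framed}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1.} \em}{\medskip}

\newcommand{\ov}{\text{\bf OV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bit}{\operatorname{bit}}
\newcommand{\IP}{\operatorname{IP}}

\title{Counting Orthogonal Vectors Is as Hard\\ on Random Instances as in the Worst Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
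\maketitle

\begin{abstract}
The {\sc Orthogonal Vectors} (\ov{}) problem asks for an orthogonal pair in two lists of $n$ vectors from $\{0,1\}^d$. According to the \emph{OV Conjecture} (OVC), this takes $n^{2-o(1)}$ time in the worst case once $d=\omega(\log n)$. Random instances have appeared to be easier. Kane and Williams gave subquadratic formulas for every fixed density of ones, and it has been open whether OVC implies hardness on any natural distribution, even for counting the orthogonal pairs.

We give a tight worst-case to average-case reduction for counting, on instances whose bits are all independent. One list is uniformly random, and the bits of the other are $1$ with a small probability $p$.
\begin{compactitem}
\item The counting and parity versions of OVC are \emph{equivalent} to their average-case versions on these instances. In particular, OVC is false if for some $\eps>0$ and all constants $p$ and $c$, one can find the count in dimension $c\log n$ in $n^{2-\eps}$ time with probability $n^{-o(1)}$, or its parity with probability $1/2+n^{-o(1)}$.
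\item Under OVC we find the threshold for hardness when $\beta=pd/\log n$ tends to $0$. Counting is truly subquadratic if $p\ge\beta^{O(1)}$, and needs $n^{2-o(1)}$ time if $p\le\beta^{\omega(1)}$.
\end{compactitem}
The method also applies to related problems:
\begin{compactitem}
\item Under OVC, nearly quadratic time is needed to count the matches of random partial match queries, and to compute the distribution of Hamming distances between two \emph{uniformly} random lists.
\item Under the $k$-OV conjecture, the parity of $k$-\ov{} needs $n^{k-\eps}$ time on a simple explicit distribution. The previous bound was $n^{\Omega(\sqrt k)}$.
\end{compactitem}
\end{abstract}

\section{Introduction}

This paper concerns random instances of the following problem.

\begin{framed}
\noindent{\sc Orthogonal Vectors} (\ov{})\\
Given: lists $A$ and $B$, each holding $n$ vectors from $\{0,1\}^d$\\
Decide: Is $\langle a,b\rangle=0$ for some $a\in A$ and $b\in B$?
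\end{framed}

We write $\#\ov$ for the problem of counting the orthogonal pairs, and $\oplus\ov$ for the problem of finding the parity of that count. In $k$-\ov{} there are $k$ lists, and a $k$-tuple is orthogonal if no coordinate is $1$ in all of its vectors. Trying every pair solves \ov{} in $O(n^2d)$ time. In dimension $c\log n$, the polynomial method solves both \ov{} and $\#\ov$ in $n^{2-1/O(\log c)}$ time~\cite{AWY15,CW16}. This saving fades as $c$ grows, and it is conjectured that it must.

\begin{conjecture}[OVC]
For each $\eps>0$ there is a constant $c$ for which no bounded-error randomized algorithm decides \ov{} in dimension $c\log n$ in $O(n^{2-\eps})$ time.
\end{conjecture}

The \emph{$k$-OV conjecture} is the same statement for $k$-\ov{} and time $O(n^{k-\eps})$. OVC underlies the quadratic lower bounds for Edit Distance~\cite{BI15} and many other problems. Its traditional justification was the Strong Exponential Time Hypothesis~\cite{Wil05}. That hypothesis has recently been announced to be false, while OVC and the $k$-OV conjecture remain open (see the account in~\cite{Chu26}). It is therefore all the more important to understand \ov{} directly.

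Kane and Williams~\cite{KW19} began two lines of such work. They proved OVC for formulas and branching programs, and versions of it are now known for monotone and constant-depth circuits~\cite{CLSS26,Chu26}. They also asked how \ov{} behaves on product distributions. Here the results have been algorithms. When all bits are independent with a fixed bias, \ov{} has subquadratic formulas~\cite{KW19}, the orthogonal pairs can be counted in subquadratic time~\cite{DLV20}, and detection is faster than the best known worst-case bound~\cite{AAZ24}. Dalirrooyfard, Lincoln and Vassilevska Williams~\cite{DLV20} raised the question of whether \ov{} is hard on any natural distribution, and left open the average-case hardness of counting.

The known reductions to the average case mostly change the problem. They give hardness for evaluating a polynomial extension of \ov{} over a large field~\cite{BRSV17}, for a more expressive ``factored'' problem~\cite{DLV20}, and for counting bicliques~\cite{HS21}. The closest result to ours is due to Dalirrooyfard, Lincoln, Saha and Vassilevska Williams~\cite{DLSV25}. Under the $k$-OV conjecture, they show that $\oplus k$-\ov{} needs $n^{\Omega(\sqrt k)}$ time on a specially built distribution, for algorithms with success probability close to $1$. For $k=2$ we know of no earlier superlinear lower bound under OVC on a natural distribution.

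\subsection{Counting on Random Instances Is as Hard as in the Worst Case}

Let $\ov(p,\frac12)_{n,d}$ be the distribution in which all $2nd$ input bits are independent, the bits of $A$ are $1$ with probability $p$, and the bits of $B$ are $1$ with probability $\frac12$. Put
\[\beta=\frac{pd}{\log n}.\]
A vector of $A$ then has $\beta\log n$ ones on average, and the expected number of orthogonal pairs is $n^{2-\Theta(\beta)}$.

Logarithms are in base $2$, and algorithms run on a randomized word RAM. The parameters $p$ and $d$ may depend on $n$. We always assume that $d\le\sqrt n$, that $p\in(0,1)$ is a rational with $O(\log n)$ bits, and that both are computable in $O(n)$ time. Success probabilities are over the input and the coins, and guarantees are required for all sufficiently large $n$.

\begin{theorem}[Worst Case to Independent Bits]\label{main}
For every $\eps\in(0,\frac12]$ there is a $\delta>0$, and for every $c\ge1$ there is then a constant $C$, with the following property. Let $p,d$ satisfy $\beta\le\delta$ and $p\le\beta^C$, and let $\mathcal A$ run in $O(n^{2-\eps})$ time.
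\begin{compactenum}
\item If $\mathcal A$ solves $\#\ov$ on $\ov(p,\frac12)_{n,d}$ with probability at least $n^{-\delta}$, then worst-case $\#\ov$ on $N$ vectors of dimension $c\log N$ has a bounded-error $O(N^{2-\eps/12})$-time algorithm.
\item If $\mathcal A$ solves $\oplus\ov$ on $\ov(p,\frac12)_{n,d}$ with probability at least $\frac12+n^{-\delta}$, then the same conclusion holds for worst-case $\oplus\ov$ and \ov{}.
\end{compactenum}
\end{theorem}

The saving $\eps/12$ does not depend on $c$. Taking the constant $c$ that OVC supplies for $\eps/12$ gives a lower bound.

\begin{corollary}\label{lb}
Assume OVC. For every $\eps>0$ there are $\delta>0$ and $C$ such that, whenever $\beta\le\delta$ and $p\le\beta^C$, no $O(n^{2-\eps})$-time algorithm on $\ov(p,\frac12)_{n,d}$ solves $\#\ov$ with probability $n^{-\delta}$, or $\oplus\ov$ with probability $\frac12+n^{-\delta}$.
\end{corollary}

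For example, counting needs $n^{2-o(1)}$ time when $d=n^{0.01}$ and $p=1/d$, although a vector of $A$ then has a single one on average. The theorem also covers constant $p$ and logarithmic dimension, where it gives an equivalence.

\begin{corollary}\label{equiv}
The following statements are equivalent.
\begin{compactenum}
\item For every $\eps>0$ there is a $c$ such that worst-case $\#\ov$ in dimension $c\log n$ has no bounded-error $O(n^{2-\eps})$-time algorithm.
\item For every $\eps>0$ there are constants $p,c,\delta>0$ such that no $O(n^{2-\eps})$-time algorithm solves $\#\ov$ on $\ov(p,\frac12)_{n,\lfloor c\log n\rfloor}$ with probability $n^{-\delta}$.
\end{compactenum}
The same holds for $\oplus\ov$, with $\frac12+n^{-\delta}$ in place of $n^{-\delta}$.
\end{corollary}

This is consistent with the known algorithms. As in OVC itself, each fixed choice of constants permits some polynomial saving, but no one saving works for all choices.

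The condition $p\le\beta^C$ cannot be dropped. Without it, $A$ consists mostly of repeated vectors.

\begin{proposition}\label{ub}
If $\beta\to0$ and $p\ge\beta^C$ for a constant $C\ge1$, then $\#\ov$ on $\ov(p,\frac12)_{n,d}$ can be solved in $n^{2-1/(4C)+o(1)}$ time with probability $1-o(1)$.
\end{proposition}

\begin{proof}
Let $|a|$ be the weight of $a\in A$, and let $z=\beta^{-1/2}$. Markov's inequality for $z^{|a|}$ gives
\[\Pr[|a|\ge t]\le z^{-t}e^{pdz}=\beta^{t/2}n^{o(1)}.\]
For $t=\log n$ this is $n^{-\omega(1)}$. For $t_0=\log n/(2\log(1/p))$ it is at most $n^{-1/(4C)+o(1)}$. Also, $\{0,1\}^d$ has at most $p^{-t_0}(1+p)^d=n^{1/2+o(1)}$ vectors of weight at most $t_0$. So with probability $1-o(1)$, the list $A$ has at most $n^{1-1/(4C)+o(1)}$ distinct vectors, each of weight below $\log n$. Find them and their multiplicities by sorting, and test each against all of $B$.
\end{proof}

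Under OVC, Corollary~\ref{lb} and Proposition~\ref{ub} locate the threshold for $\beta\to0$. Counting is truly subquadratic if $\log(1/p)/\log(1/\beta)$ stays bounded, and it needs $n^{2-o(1)}$ time if this ratio tends to infinity.

\subsection{Lower Bounds for Partial Match, Hamming Distances, and $k$-OV}

Kane and Williams extended their bounds to three batch search problems. All three have counting versions that are hard on random inputs. Complementing the vectors of $B$ turns Corollary~\ref{lb} into a statement about {\sc Batch Subset Query}: it is hard to count the containments between random sets of density $p$ and uniformly random sets. The other two problems are these.

\begin{framed}
\noindent{\sc \#Batch Partial Match}\\
Given: $n$ patterns in $\{0,1,\star\}^d$ and $n$ strings in $\{0,1\}^d$\\
Output: the number of pattern--string pairs that agree wherever the pattern is not $\star$
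\end{framed}

\begin{framed}
\noindent{\sc \#Batch Hamming Neighbors}\\
Given: two lists of $n$ points in $\{0,1\}^d$\\
Output: for each $t=0,\ldots,d$, the number of pairs, one point from each list, within distance $t$
\end{framed}

\begin{theorem}\label{pm}
Corollary~\ref{lb} also holds for {\sc \#Batch Partial Match} and its parity, when the strings are uniform and each pattern symbol is independently $\star$ with probability $1-p$ and a uniform bit otherwise.
\end{theorem}

For Hamming distances, the hard distribution is the uniform one.

\begin{theorem}\label{hamming}
Assume OVC. For every $\eps>0$ there are $\delta>0$ and $C$ such that for $C\log n\le d\le\sqrt n$, no $O(n^{2-\eps})$-time algorithm solves {\sc \#Batch Hamming Neighbors} on uniformly random lists with probability $n^{-\delta}$. The same holds for counting the pairs that are orthogonal over $\F_2$.
\end{theorem}

Finally, we raise the exponent $\Omega(\sqrt k)$ of~\cite{DLSV25} to the exponent of exhaustive search.

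\begin{theorem}\label{kov}
Fix $k\ge2$ and assume the $k$-OV conjecture. For every $\eps>0$ there are constants $s,\theta,\delta>0$ and sets $T_1,\ldots,T_k\subseteq\{0,1\}^s$ with the following property. Form each vector of the $i$th list by concatenating $\lceil\theta\log n\rceil$ independent uniform elements of $T_i$. Then no $O(n^{k-\eps})$-time algorithm solves $\oplus k$-\ov{} with probability $\frac12+n^{-\delta}$.
\end{theorem}

\subsection{Intuition}

The parity of the number of orthogonal pairs is a polynomial of degree $2d$ over $\F_2$. The usual random self-reduction therefore makes $2^{\Theta(d)}=n^{\Theta(c)}$ queries, which is far too many. Our reduction rests on three ideas.

\begin{compactenum}
\item \emph{Share the vectors cheaply.} Cut worst-case vectors $u,v$ into pieces of $g$ bits, for a large constant $g$. Orthogonality becomes a product of $(c/g)\log n$ table lookups, in which $v$ supplies the tables and $u$ supplies the addresses. We hide the addresses by private information retrieval, and hide the encoded tables by random masks. Reading one bit of a table is an orthogonality test between a unit vector and the complemented table. So the shares of $u$ are sparse and random, and the shares of $v$ are uniform. Increasing $g$ enlarges the dimension, but it reduces the number of shares to an arbitrarily small power of $n$.

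\item \emph{Plant the shares, and mask their positions.} A share is not exactly a typical vector. It is a random vector conditioned on an event that is not too rare, so we can plant it in a short random list. The set of planted positions is correlated with the list. However, it is the symmetric difference of two uniformly random sets, and each of those selects a perfectly random sublist.

\item \emph{Decode from the distribution of the error.} Insert a small random instance into a much larger one whose contribution is known. The distribution of the solver's error hardly depends on the small instance. The histogram of the solver's answers is thus a shifted copy of a histogram that we can learn in advance, and the shift is the answer. This works even if the solver is almost always wrong.
\end{compactenum}

Several ingredients are borrowed. Replacing pieces of vectors by tables is familiar from~\cite{ChW19,DLV20}. Additive masking is classical~\cite{BLR93}, and the expansion of masked values into bits follows~\cite{BBB19,DLSV25}. We hide addresses with an integer version of the subcube scheme of Chor, Goldreich, Kushilevitz and Sudan~\cite{CGKS98}. Amplifying success by inserting a small instance into a large one follows Hirahara and Shimizu~\cite{HS23}.

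\section{From Sharings to Worst-Case Algorithms}

\paragraph{Counting problems and solvers.} Fix $k\ge2$. A \emph{counting problem} specifies, for each $n$, distributions $\mu_1,\ldots,\mu_k$ on strings of $O(\sqrt n)$ bits and a function $h$ from $k$-tuples of such strings to $\{-1,0,1\}$. Sampling from $\mu_i$ and evaluating $h$ must take $O(n)$ time. For a tuple of lists $X=(X_1,\ldots,X_k)$, define
\[h(X)=\sum_{x_1\in X_1,\ldots,x_k\in X_k}h(x_1,\ldots,x_k).\]
A \emph{random tuple} with given lengths has independent entries, those of the $i$th list drawn from $\mu_i$. A \emph{random instance} is a random tuple in which every list has length $n$.

An \emph{exact $\gamma$-solver} outputs $h(X)$ on a random instance with probability at least $\gamma$. A \emph{parity $\gamma$-solver} outputs $h(X)\bmod2$ with probability at least $\frac12+\gamma$. Let $G=\Z$ in the first case and $G=\Z_2$ in the second. We may assume that outputs have absolute value at most $n^k$. The \emph{error} of a run is its output minus $h(X)$, taken in $G$. Let $\nu$ be the distribution of the error on a random instance.

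\subsection{Correcting a Solver That Is Almost Always Wrong}

Fix an integer $r\le n$, and mark off $r$ disjoint segments of length $\lfloor n/r\rfloor$ in $\{1,\ldots,n\}$. Draw random instances $P_1,\ldots,P_r$ and uniform segment numbers $s_1,\ldots,s_r\in[r]$, all independently. For a tuple $X$ of lists of length at most $n/r$, let $P_j[X]$ be the result of writing each $X_i$ over the beginning of segment $s_j$ in the $i$th list of $P_j$. Define the \emph{correction term}
\[\Delta_j(X)=h(P_j[X])-h(X).\]
For now we assume that the correction terms are given. They will be precomputed in Section~\ref{sec:transfer}.

\begin{framed}
\noindent\emph{Preparation.} Run the solver on $r$ further random instances, and find its errors by brute force. Let $\hat\nu$ be their empirical distribution.

\noindent\emph{On input $X$.} For $j=1,\ldots,r$, let $z_j\in G$ be the solver's output on $P_j[X]$ minus $\Delta_j(X)$. Let $H$ be the empirical distribution of $z_1,\ldots,z_r$. Output a value $y\in\{z_1,\ldots,z_r\}$ that minimizes
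\[\max_{e\in G}|H(y+e)-\hat\nu(e)|.\]
\end{framed}

The minimization takes $O(r^3)$ time, since both distributions have support of size at most $r$.

\begin{lemma}\label{correct}
Let $X$ be a random tuple with any fixed lengths that are at most $n/r$, independent of the choices above. With a $\gamma$-solver, the procedure outputs $h(X)\in G$ with probability at least $1-768/(r\gamma^4)$.
\end{lemma}

\begin{proof}
Put $\kappa=\gamma^2/4$. We first show that $\nu$ is far from each of its shifts:
\begin{equation}\label{shift}
\max_e|\nu(e+y)-\nu(e)|\ge\kappa\qquad\text{for every nonzero }y\in G.
\end{equation}
For $G=\Z_2$ we have $\nu(0)-\nu(1)\ge2\gamma$. For $G=\Z$, the points $0,y,2y,\ldots,\lfloor2/\gamma\rfloor y$ are distinct, so one of them has mass below $\gamma/2$. Since $\nu(0)\ge\gamma$, some two consecutive points differ in mass by at least $(\gamma/2)/(2/\gamma)=\kappa$.

Conditioned on $X$, the errors on $P_1[X],\ldots,P_r[X]$ are independent with a common distribution $\nu_X$. We claim that
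\begin{equation}\label{close}
\E_X\|\nu_X-\nu\|_2^2\le1/r.
\end{equation}
In a random instance, let $Z_s$ denote the entries that would be overwritten if segment $s$ were chosen. The variables $Z_1,\ldots,Z_r$ are independent, and each is distributed as $X$. Let $F_e$ be the indicator that the error is $e$, and let $f_{e,s}(Z_s)=\E[F_e\mid Z_s]-\nu(e)$. This is the orthogonal projection of $F_e$ onto the mean-zero functions of $Z_s$. These $r$ spaces are mutually orthogonal, so $\sum_s\E f_{e,s}^2\le\E F_e^2=\nu(e)$. Moreover,
\[\nu_X(e)-\nu(e)=\frac1r\sum_{s=1}^r f_{e,s}(X).\]
By Cauchy--Schwarz, the expected square of this quantity is at most $\nu(e)/r$. Summing over $e$ proves~\eqref{close}.

The empirical distribution of $r$ independent samples is an unbiased estimate with expected squared $\ell_2$ error at most $1/r$. Let $\hat\nu_X$ be the empirical distribution of the errors on the $P_j[X]$. Then $\E\|\hat\nu_X-\nu\|_2^2\le2/r$ and $\E\|\hat\nu-\nu\|_2^2\le1/r$. By Markov's inequality, except with probability $48/(r\kappa^2)=768/(r\gamma^4)$, both $\hat\nu_X$ and $\hat\nu$ differ from $\nu$ by less than $\kappa/4$ at every point.

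Suppose this happens. Each $z_j$ equals $h(X)$ plus the $j$th error, so $H(y+e)=\hat\nu_X(e+y-h(X))$. The quantity being minimized is below $\kappa/2$ at $y=h(X)$. By~\eqref{shift}, it is above $\kappa/2$ at every other $y$. Finally, $h(X)$ is one of the candidates, because $\hat\nu_X(0)>\nu(0)-\kappa/4>0$.
\end{proof}

\subsection{The Transfer Theorem}\label{sec:transfer}

We write $[\mathcal E]$ for the indicator of a statement $\mathcal E$, and $\bit_t(x)$ for the $t$th binary digit of $x\in\{0,\ldots,2^\ell-1\}$, where $0\le t<\ell$.

\begin{definition}\label{sharing}
An \emph{$\eta$-sharing of dimension $D=O(\log n)$} for a counting problem consists of a modulus $M=2^\ell$ with $1\le\ell=O(\log n)$, a nonzero $\Lambda\in\Z_M$, coefficients $\alpha_1,\ldots,\alpha_Q\in\Z_M$ with $Q\le n^\eta$, and $k$ randomized maps. The $i$th map sends $u_i\in\{0,1\}^D$ to \emph{shares} $x_i^1,\ldots,x_i^Q$. We require:
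\begin{compactitem}
\item \emph{Hiding.} For all $i,q,u_i$, the share $x_i^q$ is distributed as $\mu_i$ conditioned on some set $S_{i,q,u_i}$ with $\mu_i(S_{i,q,u_i})\ge n^{-\eta}$.
\item \emph{Reconstruction.} For all $u_1,\ldots,u_k$ and all outcomes of the maps,
\[\sum_{q=1}^Q\alpha_q\,h(x_1^q,\ldots,x_k^q)\equiv\Lambda\cdot[u_1,\ldots,u_k\text{ are orthogonal}]\pmod M.\]
\item \emph{Efficiency.} The parameters, the maps, and membership in the sets $S_{i,q,u_i}$ are computable in $O(n)$ time.
\end{compactitem}
\end{definition}

\begin{theorem}\label{transfer}
Let $\eps\in(0,\frac12]$ and $\eta=\eps/(30k)$. Suppose that a counting problem has an $\eta$-sharing of dimension $D\ge3kc\log n$, and an $n^{-\eta}$-solver running in $O(n^{k-\eps})$ time. If this is a parity solver, suppose also that $M=2$. Then $\oplus k$-\ov{} and $k$-\ov{}, on lists of at most $N$ vectors of dimension $c\log N$, have bounded-error $O(N^{k-\eps/(6k)})$-time algorithms. If $\Lambda=1$ and $M>n^k$, then so does $\#k$-\ov{}.
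\end{theorem}

\begin{proof}
Assume $N$ is large, and set
\[n=\lceil N^{1/(3k)}\rceil,\qquad r=\lceil n^{7\eta}\rceil,\qquad J=\lceil n^{2\eta}\rceil,\qquad m=\lfloor n/(rJ)\rfloor=\Theta(n^{1-9\eta}).\]
Since $D\ge c\log N$, we can pad the input vectors with zeros to dimension $D$. Split each list into $O(N/m)$ \emph{groups} of at most $m$ vectors. For groups $U_1,\ldots,U_k$, one from each list, let $\#(U_1,\ldots,U_k)$ be their number of orthogonal tuples. We will compute $\Lambda\cdot\#(U_1,\ldots,U_k)\bmod M$ for every choice of groups. Begin by generating the shares of each input vector, once and independently.

\paragraph{Planting the shares.} Fix a group $U$ in the $i$th list and an index $q$. For each $u\in U$, draw a \emph{run} of $J$ independent samples from $\mu_i$. If some sample lies in $S_{i,q,u}$, replace the first such sample by the $q$th share of $u$, and mark its position. This does not change the distribution of the run. Indeed, given its position, the replaced sample is independent of the others and is distributed as $\mu_i$ conditioned on $S_{i,q,u}$, exactly like the share.

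Concatenate the runs into a list $Y_{U,q}$. It consists of at most $mJ\le n/r$ independent samples from $\mu_i$. A run has no mark with probability at most $(1-n^{-\eta})^J\le e^{-n^\eta}$. There are $n^{O(1)}$ runs in all, so with probability $1-o(1)$ every run has a mark.

\paragraph{Masking the marks.} Let $\chi$ be the indicator vector of the marked positions of $Y_{U,q}$. Choose a uniform vector $\rho^0$ over $\Z_M$ of the same length, and put $\rho^1=\chi-\rho^0\bmod M$. For $\tau\in\{0,1\}$ and $0\le t<\ell$, the \emph{derived list} $X_{U,q,\tau,t}$ consists of the entries of $Y_{U,q}$ in the positions where $\bit_t(\rho^\tau)=1$. Each $\rho^\tau$ by itself is uniform and independent of $Y_{U,q}$. Hence each derived list, conditioned on its length, consists of independent samples from $\mu_i$. Derived lists of different groups are independent.

We have $\sum_{\tau,t}2^t\bit_t(\rho^\tau)\equiv\chi\pmod M$ in every position. Therefore
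\[W_q:=\sum_{\tau_1,\ldots,\tau_k}\ \sum_{t_1,\ldots,t_k}2^{t_1+\cdots+t_k}\,h(X_{U_1,q,\tau_1,t_1},\ldots,X_{U_k,q,\tau_k,t_k})\]
is congruent modulo $M$ to the sum of $h$ over all tuples of marked entries of $Y_{U_1,q},\ldots,Y_{U_k,q}$. If every run has a mark, reconstruction gives
\begin{equation}\label{combine}
\sum_q\alpha_qW_q\equiv\Lambda\cdot\#(U_1,\ldots,U_k)\pmod M.
\end{equation}

\paragraph{Evaluating the sum.} The left side of~\eqref{combine} involves $Q(2\ell)^k\le n^{2\eta}$ values $h(X)$. Conditioned on its lengths, each such $X$ is a random tuple. We compute these values by Lemma~\ref{correct}, using the same $P_j$, $s_j$ and $\hat\nu$ throughout. Values in $G$ suffice, because $M=2$ when $G=\Z_2$. For a fixed choice of groups, the probability that any value is wrong is at most
\[n^{2\eta}\cdot768\,n^{4\eta}/r=o(1).\]
Repeat the entire construction independently $O(\log N)$ times, and take the majority answer for each choice of groups. All answers are then correct with probability at least $1-1/N$.

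\paragraph{Precomputing the correction terms.} The $i$th list of $P_j[X]$ consists of $X_i$ and a remainder $R_i$ of entries that were not overwritten. The remainder depends only on $j$ and the \emph{length} of $X_i$. Expanding $h(P_j[X])$ gives $2^k$ terms, one for each way of choosing between $X_i$ and $R_i$ in every list. The correction $\Delta_j(X)$ is the sum of the terms that use at least one remainder. Each of those terms is determined by $j$, by at most $k-1$ derived lists, and by the lengths of the other lists.

Each input list has $O((N/m)Q\ell)\le N$ derived lists, and there are at most $n\le N$ possible lengths. So only $O(rnN^{k-1})$ terms can ever be needed. We tabulate them by brute force in $O(n^{k+1})$ time each, for a total of
\[O(N^{k-1}n^{k+3})=O(N^{k-1/6}).\]
This bound also covers building the derived lists and $\hat\nu$. Afterwards, each $\Delta_j(X)$ costs $O(1)$ table lookups.

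\paragraph{Running time and conclusion.} Writing down $P_j[X]$ takes $O(n^{3/2})\le O(n^{k-\eps})$ time, and $r^3\le n$. Each value $h(X)$ thus costs $O(rn^{k-\eps})$. Over all choices of groups, one repetition costs
\[O\big((N/m)^k\cdot n^{2\eta}\cdot rn^{k-\eps}\big)=O\big(N^kn^{9(k+1)\eta-\eps}\big)\le O\big(N^kn^{-0.55\eps}\big).\]
With the tables and the $O(\log N)$ repetitions, the total is $O(N^{k-\eps/(6k)})$.

The additive order of $\Lambda$ in $\Z_M$ is even, so~\eqref{combine} determines the parity of $\#(U_1,\ldots,U_k)$. If $\Lambda=1$ and $M>n^k$, it determines the number itself. Summing over the groups solves $\oplus k$-\ov{} or $\#k$-\ov{}, respectively.

To decide $k$-\ov{}, keep each input vector independently with probability $\frac12$ and compute the parity. If there is no orthogonal tuple, the parity is $0$. Otherwise it is a nonzero multilinear polynomial of degree $k$ over $\F_2$ in the selection bits, so it is $1$ with probability at least $2^{-k}$. A constant number of trials suffices.
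\end{proof}

\section{Lower Bounds}

It remains to construct a sharing for each of our distributions.

\subsection{Lower Bound for Independent Bits}

\begin{reminder}{Theorem~\ref{main}}
For $\beta\le\delta(\eps)$ and $p\le\beta^{C(\eps,c)}$, an exact or parity $n^{-\delta}$-solver for $\ov(p,\frac12)_{n,d}$ running in $O(n^{2-\eps})$ time gives an $O(N^{2-\eps/12})$-time algorithm for the corresponding worst-case problem, and for \ov{}, in dimension $c\log N$.
\end{reminder}

\begin{proof}
Here $k=2$ and $h(a,b)=[\langle a,b\rangle=0]$. The distribution $\mu_1$ has independent $p$-biased bits, and $\mu_2$ is uniform. Put $\eta=\eps/60$. We construct an $\eta$-sharing of dimension at least $6c\log n$ with $\Lambda=1$. We use $\ell=1$ for a parity solver and $\ell=\lfloor2\log n\rfloor+1$ for an exact solver. Theorem~\ref{transfer} then gives both parts.

\paragraph{Parameters.} Choose a rational $\theta\in(0,\frac14]$ so small that
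\begin{equation}\label{theta}
4\theta+2\theta\log(5/\theta)\le\eta.
\end{equation}
In particular $6\theta\le\eta$. Let $\delta=\theta/2$, which depends only on $\eps$ and is less than $\eta$. Given $c$, set
\[g=\lceil6c/\theta\rceil,\qquad L=2^g,\qquad C=8L.\]
Let $\lambda=\log(1/p)$. From $p\le\beta^C\le2^{-C}$ we get $\lambda\ge8L$. We also have $\beta\ge p^{1/C}\ge\sqrt p$. Hence $\sqrt n\ge d\ge\beta/p\ge2^{\lambda/2}$, and so $\lambda\le\log n$. Define
\[w=\left\lfloor\frac{\lambda}{2L}\right\rfloor,\qquad K=\left\lceil\frac{\theta\log n}{w}\right\rceil.\]
Since $L\ge1/\theta$, we have $\lambda/(4L)\le w\le\theta\log n$. It follows that
\begin{equation}\label{params}
\theta\log n\le wK\le2\theta\log n,\qquad K\le\tfrac12\log n,\qquad\lambda K\le C\theta\log n.
\end{equation}
The sharing has dimension $D=gwK\ge6c\log n$. We cut a vector $u\in\{0,1\}^D$ into pieces $u_{j,e}\in\{0,1\}^g$, indexed by $j\in[K]$ and $e\in[w]$.

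\paragraph{The code.} A \emph{label} is a tuple $(E_1,\ldots,E_w)$ of subsets of $\{0,1\}^g$. The number of labels is
\[2^{wL}\le2^{\lambda/2}\le\beta/p\le d/(2K).\]
Let $T$ be the largest multiple of $2^{wL}$ that is at most $d/K$. Then $T\ge d/(2K)\ge\beta/p$. Choose $K$ disjoint \emph{blocks} of $T$ coordinates in $[d]$, and label the coordinates so that every label occurs equally often in each block.

For $v\in\{0,1\}^D$ and a coordinate $i$ in block $j$ with label $(E_1,\ldots,E_w)$, define the integer
\[V_v(i)=\prod_{e=1}^w\big|\{y\in E_e:\langle y,v_{j,e}\rangle=0\}\big|.\]

\paragraph{Shares of $u$.} Independently for each block $j$, choose a uniform label $(E_1,\ldots,E_w)$. For each $\sigma\in\{0,1\}^w$, modify this label by inserting $u_{j,e}$ into $E_e$ when $\sigma[e]=0$, and deleting $u_{j,e}$ from $E_e$ when $\sigma[e]=1$. Let $i(j,\sigma)$ be a uniform coordinate of block $j$ among those with the modified label. The two versions of the $e$th factor of $V_v$ differ by $[\langle u_{j,e},v_{j,e}\rangle=0]$. Hence for every $v$,
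\begin{equation}\label{decode}
\sum_{\sigma\in\{0,1\}^w}(-1)^{|\sigma|}\,V_v(i(j,\sigma))=\prod_{e=1}^w[\langle u_{j,e},v_{j,e}\rangle=0].
\end{equation}

A share index is a sequence $q=(\sigma_j,\tau_j,t_j)_{j\in[K]}$ with $\sigma_j\in\{0,1\}^w$, $\tau_j\in\{0,1\}$ and $0\le t_j<\ell$. The share $a^q$ of $u$ has ones in exactly the $K$ coordinates $i(1,\sigma_1),\ldots,i(K,\sigma_K)$.

\paragraph{Shares of $v$.} For each coordinate $i$ in a block, choose $R^0(i)\in\Z_M$ uniformly and independently, and put $R^1(i)=V_v(i)-R^0(i)\bmod M$. For $i$ in block $j$, set
\[b^q[i]=1-\bit_{t_j}(R^{\tau_j}(i)).\]
Fill the coordinates outside the blocks with independent uniform bits.

\paragraph{Reconstruction.} By construction,
\[h(a^q,b^q)=\prod_{j=1}^K\bit_{t_j}\big(R^{\tau_j}(i(j,\sigma_j))\big).\]
Set $\alpha_q=\prod_j(-1)^{|\sigma_j|}2^{t_j}$. The sum over $q$ factors over the blocks, and~\eqref{decode} gives
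\begin{align*}
\sum_q\alpha_q\,h(a^q,b^q)&=\prod_{j=1}^K\sum_{\sigma}(-1)^{|\sigma|}\sum_{\tau,t}2^t\bit_t\big(R^\tau(i(j,\sigma))\big)\\
&\equiv\prod_{j=1}^K\sum_\sigma(-1)^{|\sigma|}\,V_v(i(j,\sigma))=[\langle u,v\rangle=0]\pmod M.
\end{align*}
Indices with $t_1+\cdots+t_K\ge\ell$ have $\alpha_q\equiv0$, and we discard them. Using $\ell+K\le3\log n$ and $K\le2\theta\log n$, together with~\eqref{theta} and~\eqref{params}, the number of remaining indices is
\[Q\le2^{wK}\,2^K\binom{\ell+K}{K}\le n^{4\theta}\,(5/\theta)^{2\theta\log n}\le n^\eta.\]

\paragraph{Hiding.} Fix $q$. The values $R^{\tau_j}(i)$ used by $b^q$ are independent and uniform, so $b^q$ is uniform on $\{0,1\}^d$.

Call a coordinate of block $j$ \emph{allowed} if its label satisfies $u_{j,e}\in E_e\Leftrightarrow\sigma_j[e]=0$ for all $e$. Each block has $T2^{-w}$ allowed coordinates. The coordinates $i(j,\sigma_j)$ are independent, and each is uniform among the allowed coordinates of its block. Let $S$ be the set of vectors that have a one in exactly one allowed coordinate of each block, and zeros everywhere else. Then $a^q$ is uniform on $S$. All vectors in $S$ have weight $K$, so this is the distribution $\mu_1$ conditioned on $S$. Finally,
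\[\mu_1(S)=(pT2^{-w})^K(1-p)^{d-K}\ge\beta^K\cdot2^{-wK}\cdot4^{-pd}.\]
By~\eqref{params}, $\beta^K\ge2^{-\lambda K/C}\ge n^{-\theta}$ and $2^{-wK}\ge n^{-2\theta}$. Also $4^{-pd}=n^{-2\beta}\ge n^{-\theta}$. Thus $\mu_1(S)\ge n^{-4\theta}\ge n^{-\eta}$.

\paragraph{Efficiency.} Computing all shares of a vector, or testing membership in $S$, takes $Qd\,(\log n)^{O(1)}=O(n)$ time. This completes the construction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{equiv}]
A worst-case algorithm is also an average-case algorithm, so (2) implies (1). Now assume (1), and fix $\eps\le\frac12$. Let $c_0\ge1$ be the constant that (1) gives for $\eps/12$, and take $\delta,C$ from Theorem~\ref{main} for $\eps$ and $c_0$. Choose a rational constant $p\le(\delta/2)^C$, and let $d=\lfloor(\delta/p)\log n\rfloor$. For large $n$ we have $\delta/2\le\beta\le\delta$, and hence $p\le\beta^C$. Theorem~\ref{main} now gives (2). The proof for parity is identical.
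\end{proof}

\begin{proof}[Proof of Theorem~\ref{pm}]
Use the sharing above, and turn $a^q$ into a pattern by writing $0$ for each one and $\star$ for each zero. This pattern matches $b^q$ exactly when $\langle a^q,b^q\rangle=0$, so reconstruction is unchanged. The patterns obtained from $S$ are equally likely under the pattern distribution. Their total probability is $2^{-K}\mu_1(S)\ge n^{-6\theta}\ge n^{-\eta}$. Apply Theorem~\ref{transfer}, with the constant $c$ that OVC supplies for $\eps/12$.
\end{proof}

\subsection{Lower Bound for $k$-OV}\label{sec:kov}

The two remaining theorems use a simpler sharing. Fix $k$ and $\eps\le\frac12$. Let $c$ be the constant that the $k$-OV conjecture supplies for the saving $\eps/(6k)$. Set
\[\eta=\frac{\eps}{30k},\qquad\theta=\frac{\eta}{2k},\qquad K=\lceil\theta\log n\rceil,\qquad g=\lceil3kc/\theta\rceil,\qquad L=2^g.\]
(We may take $\eps$ rational.) For $y\in\{0,1\}^g$, let $z(y)\in\F_2^L$ list the values of all $2^g$ multilinear monomials in the bits of $y$. For $z_1,\ldots,z_k\in\F_2^L$, let $\IP(z_1,\ldots,z_k)=\sum_e\prod_iz_i[e]\in\F_2$. If $y_1,\ldots,y_k$ have exactly $t$ ones in common, then exactly $2^t$ monomials are $1$ on all of them. Therefore
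\[\IP(z(y_1),\ldots,z(y_k))=[y_1,\ldots,y_k\text{ are orthogonal}].\]

Let $D=gK\ge3kc\log n$, and cut $u_i\in\{0,1\}^D$ into pieces $u_{i,1},\ldots,u_{i,K}$ of $g$ bits. Choose $z_{i,j}^0\in\F_2^L$ uniformly and independently, and put $z_{i,j}^1=z_{i,j}^0+z(u_{i,j})$. Since $\IP$ is multilinear, for each $j$ we have, in $\F_2$,
\begin{equation}\label{multi}
\sum_{\sigma\in\{0,1\}^k}\IP(z_{1,j}^{\sigma_1},\ldots,z_{k,j}^{\sigma_k})=[u_{1,j},\ldots,u_{k,j}\text{ are orthogonal}].
\end{equation}
For an index $q=(\sigma_{i,j})\in\{0,1\}^{k\times K}$, the \emph{raw share} of $u_i$ is $(z_{i,1}^{\sigma_{i,1}},\ldots,z_{i,K}^{\sigma_{i,K}})$. Each raw share is uniform, and there are $Q=2^{kK}\le n^\eta$ indices for large $n$.

\begin{reminder}{Theorem~\ref{kov}}
Under the $k$-OV conjecture, there are sets $T_1,\ldots,T_k$ of constant size such that $\oplus k$-\ov{}, on concatenations of $\lceil\theta\log n\rceil$ random elements of these sets, cannot be solved in $O(n^{k-\eps})$ time with probability $\frac12+n^{-\delta}$.
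\end{reminder}

\begin{proof}
Let $\Omega$ be the set of tuples in $(\F_2^L)^k$ on which $\IP$ vanishes, and let $s=|\Omega|$. For $z\in\F_2^L$, let $\phi_i(z)\in\{0,1\}^\Omega$ be the indicator of the tuples whose $i$th entry is $z$. These vectors are nonzero and have disjoint supports, so $\phi_i$ is injective. Let $T_i$ be its image.

The vectors $\phi_1(z_1),\ldots,\phi_k(z_k)$ have a common one exactly when $(z_1,\ldots,z_k)\in\Omega$. In other words, they are orthogonal exactly when $\IP(z_1,\ldots,z_k)=1$.

Define the shares by applying $\phi_i$ to each of the $K$ parts of a raw share. Every share then has exactly the distribution in the theorem. The orthogonality indicator of a tuple of shares is the product of its $K$ values of $\IP$. Multiplying~\eqref{multi} over $j$ gives reconstruction with $M=2$, $\Lambda=1$ and all $\alpha_q=1$. By Theorem~\ref{transfer}, an algorithm as in the statement, with $\delta=\eta$, would contradict the choice of $c$.
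\end{proof}

\subsection{Lower Bound for Uniformly Random Vectors}

\begin{reminder}{Theorem~\ref{hamming}}
Under OVC, on uniformly random lists of dimension $d\ge C\log n$, no $O(n^{2-\eps})$-time algorithm solves {\sc \#Batch Hamming Neighbors}, or counts the pairs orthogonal over $\F_2$, with probability $n^{-\delta}$.
\end{reminder}

\begin{proof}
Use the parameters of Section~\ref{sec:kov} with $k=2$, and set $\delta=\eta$ and $C=L$. Then $d\ge KL+6$ for large $n$. By appending zeros to the vectors $z(u_{i,1})$ before masking them, we can give the raw shares any length that is at least $KL$. They remain uniform, and~\eqref{multi} still holds.

First consider orthogonality over $\F_2$. Take raw shares $a^q,b^q$ of length $d$, and let $h(a,b)=(-1)^{\langle a,b\rangle}$. The number of pairs orthogonal over $\F_2$ determines $h(A,B)$, so an algorithm for it is an exact solver. We have
\[\sum_qh(a^q,b^q)=\prod_{j=1}^K\ \sum_{\sigma_1,\sigma_2\in\{0,1\}}(-1)^{\IP(z_{1,j}^{\sigma_1},\,z_{2,j}^{\sigma_2})}=\prod_{j=1}^K(4-2o_j),\]
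where $o_j$ counts the ones among the four values of $\IP$ in the $j$th factor. By~\eqref{multi}, $o_j$ is odd exactly when the $j$th pieces of $u_1$ and $u_2$ are orthogonal. Thus
\[\sum_qh(a^q,b^q)\equiv2^K\cdot[\langle u_1,u_2\rangle=0]\pmod{2^{K+1}}.\]
This is an $\eta$-sharing with $M=2^{K+1}$ and $\Lambda=2^K$, and Theorem~\ref{transfer} applies.

For Hamming distances, let $h(a,b)=\cos(\pi\operatorname{dist}(a,b)/2)\in\{-1,0,1\}$. The output of {\sc \#Batch Hamming Neighbors} determines $h(A,B)$. Take raw shares of length $d-6$. For each raw share, let $\xi$ be the one string in $\{000,100,110,111\}$ that brings its weight to a multiple of $4$. Append $\xi000$ to the shares of the first list, and $000\xi$ to those of the second. Inner products do not change. Since $\operatorname{dist}(a,b)=|a|+|b|-2\langle a,b\rangle$, we have $h(a,b)=(-1)^{\langle a,b\rangle}$ on all shares, and reconstruction holds as before. Each share is uniform on a subset of $\{0,1\}^d$ of density $2^{-6}$, so hiding holds as well. Theorem~\ref{transfer} again contradicts the choice of $c$.
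\end{proof}

\section{Conclusion}

Theorem~\ref{main} can be read in two ways. If OVC is true, then independent coin flips produce instances on which counting is quadratically hard, and this holds for all but a polynomially small fraction of them. Conversely, to refute OVC it is enough to predict a single parity bit of such instances with a slight advantage.

Two questions are left open. The first is whether counting is hard when both lists have the \emph{same} density, as in the distribution of Kane and Williams. Our proof needs the asymmetry, since one list holds addresses and the other holds tables. The second concerns detection. Our \ov{} instances contain many orthogonal pairs, so deciding whether one exists is trivial, and we prove no average-case hardness for the decision problem. K\"uhnemann, Polak and Rosen~\cite{KPR25} have proposed a planted distribution on which finding a solution may be hard. We do not know whether its hardness follows from any worst-case assumption.

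\end{document}
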